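\documentclass[reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks,linkcolor=blue,citecolor=blue}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\one}{\mathbf 1}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\VMO}{\mathrm{VMO}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Carl}{Carl}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

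\begin{document}

\title[Hardy spaces and noncommutative $L_1$-spaces]{Hardy spaces and complemented subspaces of noncommutative $L_1$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cM$ be an arbitrary von Neumann algebra.
We prove that the Hardy space $H^1$ is not isomorphic to a complemented subspace of the predual of $\cM$, and that $\BMO$ is not isomorphic to a complemented subspace of any $C^*$-algebra.
The obstruction grows very slowly: the least constant with which the identity of the $N$-dimensional dyadic $\BMO$ space factors through a $C^*$-algebra is $(\log\log N)^{1+o(1)}$.
We obtain corresponding non-complementation results for the trace class part of every infinite nest algebra, and for the quotient of $C(K)$ by every proper uniform algebra.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The predual $\cM_*$ of a von Neumann algebra $\cM$ is called a \emph{noncommutative $L_1$-space}.
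For a complex Banach space $X$, set
\[
\gamma(X):=\inf\norm{T}\norm{S},
\]
where the infimum runs over all $C^*$-algebras $\cA$ and all bounded linear operators $T:X\to\cA$, $S:\cA\to X$ with $S\circ T=\one_X$.
Thus, $\gamma(X)<\infty$ precisely when $X$ is isomorphic to a complemented subspace of a $C^*$-algebra.
If $X$ is isomorphic to a complemented subspace of a noncommutative $L_1$-space, then $\gamma(X^*)<\infty$.

Several restrictions on spaces with $\gamma(X)<\infty$ are known.
They satisfy the noncommutative Grothendieck inequality of Pisier and Haagerup \cite{P78,H85}, their duals have cotype $2$ \cite{TJ74}, and they have Pe{\l}czy\'nski's property (V) by a theorem of Pfitzner \cite{Pf94}.
Pisier showed that the reflexive ones are isomorphic to Hilbert spaces \cite[Theorem~2]{P92}.
A structure theorem is available for completely contractive projections on noncommutative $L_1$-spaces \cite{NO02}, but it does not apply to projections which are merely bounded.

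The \emph{Hardy space} $H^1$ consists of the functions in $L_1(\mathbb T)$ whose negative Fourier coefficients vanish.
Newman proved that it is uncomplemented in $L_1(\mathbb T)$ \cite{N61}.
In fact, no isomorphic copy of $H^1$ is complemented in a commutative $L_1$-space: Paley's theorem provides a complemented copy of $\ell_2$ in $H^1$, which is incompatible with the Dunford--Pettis property (see, e.g., \cite{W91}).
This argument breaks down already for the trace class $S_1$, in which $\ell_2$ is complemented.
One is therefore led to the following problem:
\begin{quote}
Is $H^1$ isomorphic to a complemented subspace of a noncommutative $L_1$-space?
Is $\BMO$ isomorphic to a complemented subspace of a $C^*$-algebra?
\end{quote}
None of the restrictions listed above decides it.
The dual of $H^1$ is a quotient of $L_\infty(\mathbb T)$, so it has every property of $C^*$-algebras that passes to quotients.
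Moreover, Kwapie\'n and Pe{\l}czy\'nski proved that the complemented reflexive subspaces of $H^1$ are Hilbertian \cite{KP76}.
The closest earlier result that we know is due to Kislyakov \cite{K83}: the bounded Hankel matrices, which form one particular copy of $(H^1)^*$, are uncomplemented in $B(\ell_2)$.
To the best of our knowledge, the problem has remained open for arbitrary copies, even in $B(\ell_2)$.
We solve it in the negative, with no assumption on the algebra.

\begin{theorem}\label{thm:main}
Let $\cM$ be a von Neumann algebra and let $\cA$ be a $C^*$-algebra.
\begin{enumerate}[label=(\Alph*)]
\item $H^1$ is not isomorphic to a complemented subspace of $\cM_*$.
\item None of the following spaces is isomorphic to a complemented subspace of $\cA$: $\BMO(\mathbb T)$, $\VMO(\mathbb T)$, the bounded Hankel matrices, and the compact Hankel matrices.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} follows from a finite-dimensional estimate.
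For a dyadic interval $I\subseteq[0,1)$, define its \emph{level} $\ell(I)$ by $|I|=2^{-\ell(I)}$, and let $\cD_n:=\{I:0\le\ell(I)<n\}$.
The \emph{dyadic $\BMO$ space} $\BMO_n$ is the $(2^n-1)$-dimensional space of scalar families $x=(x_I)_{I\in\cD_n}$ with the norm
\[
\norm{x}_{\BMO_n}:=\max_{Q\in\cD_n}\Big(\frac1{|Q|}\sum_{I\subseteq Q}|x_I|^2|I|\Big)^{1/2}.
\]
If only commutative $C^*$-algebras are allowed, then the factorization constant of $\BMO_n$ has order $\sqrt n$ (see Remark~\ref{rem:commutative} below).
Noncommutative algebras do exponentially better.

\begin{theorem}\label{thm:quant}
For all sufficiently large $n$,
\[
e^{-3\sqrt{\log\log n}}\,\log n\le\gamma(\BMO_n)\le2\log_2n+3.
\]
In particular, $\gamma(\BMO_n)=(\log n)^{1+o(1)}$.
\end{theorem}

For the upper estimate, we compare $\BMO_n$ with an intersection of weighted $\ell_2$-norms indexed by a tree of depth about $\log_2n$.
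In Section~\ref{s3}, we embed every such intersection complementably into a $C^*$-algebra acting on a Fock space.
For trees of depth one, this is a form of the free Rosenthal inequality of Voiculescu \cite{V98}, whose complemented version appears in the work of Junge and Parcet \cite[Lemma~1.3]{JP08}.
The lower estimate, which is the main part of the paper, is proved in Section~\ref{s4}.
Given a factorization, we compress the image of each basis vector by resolvents built from the images of the vectors at coarser levels.
The compressed vectors are controlled by the noncommutative Grothendieck inequality.
On the other hand, the Carleson condition shows that, on average over scales, the compressions change the vectors very little.

Our first application concerns triangular operators.
A \emph{nest} $\cN$ is a totally ordered set of orthogonal projections on a Hilbert space $H$, and $\Alg\cN$ is the algebra of operators leaving their ranges invariant.
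For $1<p<\infty$, the upper triangular part of the Schatten class $S_p$ is isomorphic to $S_p$ \cite{AL75}.
For $p=1$, the triangular projection is unbounded \cite{KP70}, and Arias showed that the spaces $S_1\cap\Alg\cN$ fall into several isomorphism classes \cite{A94}.
Let $T_1^N$ denote the upper triangular $N\times N$ matrices with the trace norm.

\begin{corollary}\label{cor:nest}
For a nest $\cN$ on $H$, the following are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item $S_1(H)\cap\Alg\cN$ is isomorphic to a complemented subspace of a noncommutative $L_1$-space;
\item $B(H)/\Alg\cN$ is isomorphic to a complemented subspace of a $C^*$-algebra;
\item $\cN$ is finite.
\end{enumerate}
Moreover, $\bigoplus_{N\ge1}^{\ell_1}T_1^N$ is not isomorphic to a complemented subspace of a noncommutative $L_1$-space.
In particular, it is not isomorphic to $\bigoplus_{N\ge1}^{\ell_1}S_1^N$.
\end{corollary}

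A \emph{uniform algebra} on a compact Hausdorff space $K$ is a closed subalgebra $A\subseteq C(K)$ which contains the constants and separates points.
It is \emph{proper} if $A\ne C(K)$.
Solving a problem of Glicksberg \cite{G64}, Kislyakov proved that a proper uniform algebra is never complemented in $C(K)$ \cite{K89} (see also \cite{GK01}).
If $A$ were complemented, then $C(K)/A$ would be isomorphic to a complemented subspace of $C(K)$.
Hence, the next result strengthens his theorem.

\begin{corollary}\label{cor:uniform}
Let $A$ be a proper uniform algebra on $K$.
Then, $C(K)/A$ is not isomorphic to a complemented subspace of any $C^*$-algebra.
\end{corollary}

Both corollaries are proved in Section~\ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Basic facts and notation}
All Banach spaces are complex, and $B_X$ is the closed unit ball of $X$.
We say that $X$ \emph{contains the spaces $E_n$ uniformly complemented} if there are operators $\alpha_n:E_n\to X$ and $\omega_n:X\to E_n$ with $\omega_n\alpha_n=\one_{E_n}$ and $\sup_n\norm{\alpha_n}\norm{\omega_n}<\infty$.
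In this case, taking adjoints gives
\begin{equation}\label{eq:local}
\gamma(X^*)<\infty\quad\Longrightarrow\quad\sup_n\gamma(E_n^*)<\infty.
\end{equation}
The bidual of a $C^*$-algebra is a unital $C^*$-algebra.
Hence, $\gamma(X^{**})\le\gamma(X)$, and unital algebras suffice to compute $\gamma(X)$ when $X$ is finite-dimensional.

\subsection{Hardy and $\BMO$ spaces}
For a nonnegative family $c=(c_I)_{I\in\cD_n}$, its \emph{Carleson constant} is
\[
\Carl(c):=\max_{W\in\cD_n}\frac1{|W|}\sum_{I\subseteq W}c_I|I|.
\]
Note that $c_I\le\Carl(c)$ for all $I$.
If $c$ is supported on $\cG\subseteq\cD_n$, then it suffices to take the maximum over $W\in\cG$, as one sees by considering the maximal members of $\cG$ inside a given interval.
For $n'\le n$, the space $\BMO_{n'}$ is a $1$-complemented subspace of $\BMO_n$.
Therefore, $\gamma(\BMO_n)$ is nondecreasing in $n$.

Let $H^1_0:=zH^1$.
The dyadic Hardy space is the completion of the span of the Haar functions in the $L_1$-norm of the square function.
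The Haar functions indexed by $\cD_n$ span a $1$-complemented subspace of it.
By Fefferman's duality theorem, the dual of this subspace is isomorphic to $\BMO_n$, with constants independent of $n$ \cite[Chapter~1]{M05}.
Maurey proved that the dyadic Hardy space is isomorphic to $H^1$ \cite{M80}.
Since $H^1_0$ is isometric to $H^1$ and complemented in it, we obtain the following.

\begin{prop}\label{prop:maurey}
There are operators $\alpha_n:\BMO_n^*\to H^1_0$ and $\omega_n:H^1\to\BMO_n^*$ such that $\omega_n\alpha_n$ is the identity and $\sup_n\norm{\alpha_n}\norm{\omega_n}<\infty$.
\end{prop}

We also recall that $\BMO(\mathbb T)$ contains a complemented copy of $(H^1)^*$ and is isomorphic to the bidual of $\VMO(\mathbb T)$.
By the theorems of Nehari and Hartman, the space of bounded Hankel matrices is isometric to $(H^1)^*$ and is the bidual of the space of compact Hankel matrices (see, e.g., \cite{Pe03}).

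\subsection{Inequalities in $C^*$-algebras}
Let $\cA$ be a unital $C^*$-algebra.
For $x\in\cA$, set
\[
q(x):=\tfrac12(x^*x+xx^*).
\]
If $\beta_t\ge0$, $\sum_t\beta_t=1$ and $0\le h\le\one$, then
\begin{equation}\label{eq:q}
q\Big(\sum_t\beta_tx_t\Big)\le\sum_t\beta_tq(x_t),\qquad
q(x-y)\le2q(x)+2q(y),\qquad
q(hxh)\le hq(x)h.
\end{equation}
We shall also use the Cauchy--Schwarz inequality
\begin{equation}\label{eq:CS}
\Big\|\sum_tx_ty_t\Big\|\le\Big\|\sum_tx_tx_t^*\Big\|^{1/2}\Big\|\sum_ty_t^*y_t\Big\|^{1/2}.
\end{equation}

Let $V$ be a bounded linear operator from $\cA$ into a Hilbert space.
The noncommutative little Grothendieck theorem (\cite{P78}, \cite[Appendix]{H85}) provides states $\varphi_1,\varphi_2$ on $\cA$ such that
$\norm{Vx}^2\le\norm{V}^2(\varphi_1(x^*x)+\varphi_2(xx^*))$ for all $x\in\cA$.
Consequently, every finite family $(x_i)$ in $\cA$ satisfies
\begin{equation}\label{eq:GT}
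\sum_i\norm{Vx_i}^2\le4\norm{V}^2\Big\|\sum_iq(x_i)\Big\|.
\end{equation}

The next lemma is an operator version of a telescoping argument familiar from least squares estimation (cf.\ \cite{LW82}).

\begin{lemma}\label{lem:resolvent}
Let $p_0,\dots,p_{r-1}\in\cA$ satisfy $0\le p_l\le\one$, and set $h_l:=(\one+\sum_{k<l}p_k)^{-1}$ for $0\le l\le r$.
Then,
\[
\sum_{l<r}h_lp_lh_l\le2\cdot\one\qquad\text{and}\qquad\sum_{l<r}h_lp_lh_l\le2\sum_{l<r}p_l.
\]
\end{lemma}

\begin{proof}
Fix $l<r$ and let $z:=h_l^{1/2}p_lh_l^{1/2}$.
Then, $0\le z\le\one$ and $h_{l+1}=h_l^{1/2}(\one+z)^{-1}h_l^{1/2}$.
Hence,
\[
h_l-h_{l+1}=h_l^{1/2}z(\one+z)^{-1}h_l^{1/2}\ge\tfrac12h_l^{1/2}zh_l^{1/2}=\tfrac12h_lp_lh_l.
\]
Summing over $l$ gives $\sum_{l<r}h_lp_lh_l\le2(\one-h_r)$.
By functional calculus, $\one-h_r$ is dominated both by $\one$ and by $\sum_{l<r}p_l$.
\end{proof}

\section{The factorization of tree spaces through $C^*$-algebras}\label{s3}

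\subsection{A $C^*$-algebra associated with a weighted tree}
Let $\cT$ be a finite tree with root $o$, all of whose leaves have depth $d\ge1$, and let $w:\cT\to(0,\infty)$.
We write $v\preceq i$ if the vertex $v$ lies on the geodesic from $o$ to the leaf $i$, endpoints included.
The \emph{tree space} $X(\cT,w)$ consists of the scalar families $x=(x_i)$ indexed by the leaves, with the norm
\[
\norm{x}_{X(\cT,w)}:=\max_{v\in\cT}\Big(\frac1{w(v)}\sum_{i\succeq v}|x_i|^2w(i)\Big)^{1/2}.
\]

We use the Fock space of a weighted graph, as in the work of Guionnet, Jones and Shlyakhtenko \cite{GJS10}, and verify directly the facts that we need.
A \emph{walk} is a sequence $\pi=(v_0,\dots,v_k)$, $k\ge0$, of vertices in which consecutive terms are adjacent; backtracking is allowed.
Let $\mathcal F$ be the Hilbert space with orthonormal basis $(\delta_\pi)$ indexed by all walks.
Define a partial isometry $C(\pi)$ on $\mathcal F$ by
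\[
C(v_0,\dots,v_k)\,\delta_{(u_0,\dots,u_j)}:=
\begin{cases}
\delta_{(v_0,\dots,v_k,u_1,\dots,u_j)},&u_0=v_k,\\
0,&u_0\ne v_k.
\end{cases}
\]
In particular, $C(v)$ is the projection onto the span of the walks starting at $v$.
The \emph{Wick word} of $\pi$ is
\[
W(v_0,\dots,v_k):=\sum_{j=0}^kw(v_j)^{-1/2}\,C(v_0,\dots,v_j)\,C(v_k,v_{k-1},\dots,v_j)^*.
\]
We denote by $[u,v]$ the geodesic walk from $u$ to $v$.

\begin{lemma}\label{lem:wick}
The closed linear span $\cA_\cT$ of the Wick words is a $C^*$-algebra.
Moreover, for every leaf $i$, every $v\preceq i$ and every walk $\pi$,
\begin{equation}\label{eq:coefficient}
\big\langle W(\pi)\delta_{[o,v]},\delta_{[i,v]}\big\rangle=
\begin{cases}
w(v)^{-1/2},&\pi=[i,o],\\
0,&\text{otherwise}.
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
We have $W(v)=w(v)^{-1/2}C(v)$ and, for adjacent vertices $u$ and $v$,
\[
W(u,v)=w(u)^{-1/2}C(v,u)^*+w(v)^{-1/2}C(u,v)=W(v,u)^*.
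\]
Let $\pi=(v_0,\dots,v_k)$.
If $v\ne v_0$, then $W(v)W(\pi)=W(u,v)W(\pi)=0$.
Also, $W(v_0)W(\pi)$ is a multiple of $W(\pi)$.
For $u$ adjacent to $v_0$, note that
\[
C(v_0,u)^*C(v_k,\dots,v_0)^*=C(v_k,\dots,v_0,u)^*.
\]
For $j\ge1$, the product $C(v_0,u)^*C(v_0,\dots,v_j)$ equals $C(v_1,\dots,v_j)$ if $v_1=u$, and vanishes otherwise.
It follows that
\[
W(u,v_0)W(\pi)=w(v_0)^{-1/2}W(u,v_0,\dots,v_k)+w(u)^{-1/2}W(v_1,\dots,v_k),
\]
where the last term is present only if $k\ge1$ and $v_1=u$.
By induction on the length, the span of the Wick words coincides with the $*$-algebra generated by the operators $W(v)$ and $W(u,v)$.
This proves the first assertion.

The $j$-th term of $W(\pi)$ contributes to \eqref{eq:coefficient} only if $(v_k,\dots,v_j)$ is an initial part of $[o,v]$ and $(v_0,\dots,v_j)$ is an initial part of $[i,v]$.
These two geodesics meet only at $v$.
Hence, $v_j=v$ and $\pi=[i,o]$, in which case the contribution is $w(v)^{-1/2}$.
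\end{proof}

\begin{prop}\label{prop:tree}
We have $\gamma(X(\cT,w))\le2\sqrt{d+1}$.
\end{prop}

\begin{proof}
Define $T:X(\cT,w)\to\cA_\cT$ and $S:\cA_\cT\to X(\cT,w)$ by
\[
T(x):=\sum_ix_i\,w(i)^{1/2}\,W([i,o]),\qquad
S(y)_i:=\Big(\frac{w(o)}{w(i)}\Big)^{1/2}\big\langle y\delta_{(o)},\delta_{[i,o]}\big\rangle.
\]
By \eqref{eq:coefficient}, $S\circ T$ is the identity, and
\[
w(i)^{1/2}S(y)_i=w(v)^{1/2}\big\langle y\delta_{[o,v]},\delta_{[i,v]}\big\rangle,\qquad y\in\cA_\cT,\quad v\preceq i.
\]
Bessel's inequality now gives $\sum_{i\succeq v}|S(y)_i|^2w(i)\le w(v)\norm{y}^2$ for every $v$.
Thus, $\norm{S}\le1$.

Let $\norm{x}_{X(\cT,w)}\le1$.
We have $T(x)=\sum_{v\in\cT}B_vD_v^*$, where
\[
B_v:=\sum_{i\succeq v}x_i\Big(\frac{w(i)}{w(v)}\Big)^{1/2}C([i,v]),\qquad D_v:=C([o,v]).
\]
The summands of $B_v$ have orthogonal ranges, so $\norm{B_v}\le1$.
As $v$ runs over the vertices of a fixed depth, the ranges of the $B_v$ are mutually orthogonal, and so are the ranges of the $D_v$.
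Therefore,
\begin{equation}\label{eq:depth}
\Big\|\sum_vB_vB_v^*\Big\|\le d+1,\qquad\Big\|\sum_vD_vD_v^*\Big\|\le d+1.
\end{equation}

Let $E_v$ be the projection onto the span of the walks which start at $v$ and whose second vertex is a child of $v$.
Set $F_v:=C(v)-E_v$.
A walk occurring in the range of $B_vE_v$ starts at a leaf and makes its first step away from the root at $v$.
A walk occurring in the range of $D_vF_v$ starts at $o$, moves away from the root up to $v$, and then stops or turns back.
In both cases, the walk determines $v$.
Hence,
\begin{equation}\label{eq:turn}
\Big\|\sum_vB_vE_vB_v^*\Big\|\le1,\qquad\Big\|\sum_vD_vF_vD_v^*\Big\|\le1.
\end{equation}
Since
\[
T(x)=\sum_v(B_vE_v)D_v^*+\sum_vB_v(D_vF_v)^*,
\]
it follows from \eqref{eq:CS}, \eqref{eq:depth} and \eqref{eq:turn} that $\norm{T(x)}\le2\sqrt{d+1}$.
\end{proof}

\subsection{The upper estimate for dyadic $\BMO$}
We split the set of levels into dyadic blocks, as in the proof of the Rademacher--Menshov theorem.

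\begin{corollary}\label{cor:upper}
For every $n\ge2$, we have $\gamma(\BMO_n)\le2\log_2n+3$.
\end{corollary}

\begin{proof}
By monotonicity, it suffices to show that $\gamma(\BMO_n)\le2d+1$ when $n=2^d$, $d\ge1$.
A \emph{block} is a subset of $\{0,\dots,n-1\}$ of the form $\{j2^s,\dots,(j+1)2^s-1\}$.
Let $\cT$ consist of the pairs $(\Delta,Q)$, where $\Delta$ is a block and $Q\in\cD_n$ has level $\min\Delta$.
The children of $(\Delta,Q)$ are the pairs $(\Delta',Q')\in\cT$ such that $\Delta'$ is one of the two halves of $\Delta$ and $Q'\subseteq Q$.
This is a tree of depth $d$, and its leaves $(\{\ell(I)\},I)$ may be identified with the intervals $I\in\cD_n$.
With $w(\Delta,Q):=|Q|$, we obtain
\[
\norm{x}_{X(\cT,w)}^2=\max_{(\Delta,Q)\in\cT}\frac1{|Q|}\sum_{I\subseteq Q,\ \ell(I)\in\Delta}|x_I|^2|I|\le\norm{x}_{\BMO_n}^2.
\]

Conversely, fix $Q\in\cD_n$.
The set $\{\ell(Q),\dots,n-1\}$ is a disjoint union of at most $d$ blocks.
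For each of these blocks $\Delta$, partitioning $Q$ into intervals of level $\min\Delta$ gives
\[
\sum_{I\subseteq Q,\ \ell(I)\in\Delta}|x_I|^2|I|\le|Q|\norm{x}_{X(\cT,w)}^2.
\]
Thus, $\norm{x}_{\BMO_n}\le\sqrt d\norm{x}_{X(\cT,w)}$.
By Proposition~\ref{prop:tree}, $\gamma(\BMO_n)\le2\sqrt{d(d+1)}\le2d+1$.
\end{proof}

\begin{remark}\label{rem:commutative}
The families $x$ for which $x_I$ depends only on $\ell(I)$ form an isometric copy of $\ell_2^n$ in $\BMO_n$, and averaging over each level is a contractive projection onto it.
The projection constant of $\ell_2^n$ has order $\sqrt n$.
Hence, every factorization of $\one_{\BMO_n}$ through a commutative $C^*$-algebra has constant at least $c\sqrt n$.
This order is attained, since $\norm{x}_\infty\le\norm{x}_{\BMO_n}\le\sqrt n\norm{x}_\infty$.
\end{remark}

\section{The factorization constant of dyadic $\BMO$}\label{s4}

\subsection{Two consequences of a factorization}
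Until the end of Subsection~\ref{ss:decomp}, we fix a unital $C^*$-algebra $\cA$ and operators $T:\BMO_n\to\cA$, $S:\cA\to\BMO_n$ such that
\[
S\circ T=\one_{\BMO_n},\qquad\norm{T}\le1,\qquad\norm{S}\le\lambda.
\]
Let $a_I\in\cA$ be the image under $T$ of the $I$-th unit vector, and let $f_I(y):=S(y)_I$.
Then, $\norm{a_I}\le1$, $\norm{f_I}\le\lambda$ and $f_I(a_I)=1$.
For a family $b=(b_I)_{I\in\cD_n}$ in $\cA$, set
\[
\Theta(b):=\frac1n\sum_{I\in\cD_n}|I|f_I(b_I).
\]
Since $\sum_{I\in\cD_n}|I|=n$, the family $a=(a_I)$ and every family $b$ satisfy
\begin{equation}\label{eq:Theta}
\Theta(a)=1,\qquad|\Theta(b)|\le\lambda\max_I\norm{b_I}.
\end{equation}

\begin{lemma}\label{lem:two}
Let $c=(c_I)_{I\in\cD_n}$ be a nonnegative family.
Then,
\begin{equation}\label{eq:U}
\Big\|\sum_Ic_Iq(a_I)\Big\|\le\Carl(c).
\end{equation}
Moreover, for every $Q\in\cD_n$ and all $y_I\in\cA$,
\begin{equation}\label{eq:V}
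\Big|\sum_{I\subseteq Q}c_I|I|f_I(y_I)\Big|
\le2\lambda|Q|^{1/2}\Big(\sum_{I\subseteq Q}c_I|I|\Big)^{1/2}\Big\|\sum_{I\subseteq Q}c_Iq(y_I)\Big\|^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The element $\sum_Ic_Iq(a_I)$ is the average of $q(\sum_I\pm c_I^{1/2}a_I)$ over all choices of signs.
Each of these elements has norm at most $\|(c_I^{1/2})\|_{\BMO_n}^2=\Carl(c)$, which proves \eqref{eq:U}.

The operator $V:y\mapsto(|I|^{1/2}f_I(y))_{I\subseteq Q}$ maps $\cA$ into $\ell_2$ with $\norm{V}\le\lambda|Q|^{1/2}$.
Hence,
\[
\sum_{I\subseteq Q}c_I|I||f_I(y_I)|^2\le\sum_{I\subseteq Q}\big\|V(c_I^{1/2}y_I)\big\|^2
\stackrel{\eqref{eq:GT}}{\le}4\lambda^2|Q|\Big\|\sum_{I\subseteq Q}c_Iq(y_I)\Big\|.
\]
Now, \eqref{eq:V} follows from the scalar Cauchy--Schwarz inequality.
\end{proof}

We shall modify the family $a$ several times.
The modified families will satisfy \eqref{eq:U} only after consecutive levels have been grouped together, so we introduce notation for this.
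Let $\rho$ be a divisor of $n$, and let $\cD^\rho$ be the set of $Q\in\cD_n$ whose level is a multiple of $\rho$.
The \emph{layers}
\[
\cL_\rho(Q):=\{I\subseteq Q:\ell(I)<\ell(Q)+\rho\},\qquad Q\in\cD^\rho,
\]
form a partition of $\cD_n$.
For a family $b=(b_I)$ in $\cA$, define
\[
P^\rho_Q(b):=\frac1\rho\sum_{I\in\cL_\rho(Q)}q(b_I),\qquad
N_\rho(b):=\sup_c\Big\|\sum_{Q\in\cD^\rho}c_QP_Q^\rho(b)\Big\|^{1/2},
\]
where the supremum is over the nonnegative families $c$ supported on $\cD^\rho$ with $\Carl(c)\le1$.
In this notation, \eqref{eq:U} states that $N_1(a)\le1$.

\begin{lemma}\label{lem:coarse}
If $\rho r$ divides $n$, then $N_{\rho r}(b)^2\le2N_\rho(b)^2$.
\end{lemma}

\begin{proof}
For $Q\in\cD_n$, let $\widehat Q$ be the smallest member of $\cD^{\rho r}$ containing $Q$.
Let $c\ge0$ be supported on $\cD^{\rho r}$ with $\Carl(c)\le1$, and set $c'_Q:=c_{\widehat Q}/r$ for $Q\in\cD^\rho$.
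Then,
\[
\sum_{R\in\cD^{\rho r}}c_RP_R^{\rho r}(b)=\sum_{Q\in\cD^\rho}c'_QP_Q^\rho(b).
\]
Fix $W\in\cD^\rho$ and consider $\sum_{Q\subseteq W}c'_Q|Q|$.
The terms with $\widehat Q\subseteq W$ add up to $\sum_{R\subseteq W}c_R|R|\le|W|$.
The remaining terms have $\widehat Q=\widehat W$ and occupy at most $r$ levels, so they add up to at most $c_{\widehat W}|W|\le|W|$.
Thus, $\Carl(c')\le2$.
\end{proof}

\subsection{A decomposition by resolvents}\label{ss:decomp}
Fix an integer $r\ge16$.
Define $L$ and weights $(\beta_j)_{j\in\mathbb Z}$ by
\[
L:=\sum_{\sqrt r\le j\le r}\frac1j,\qquad
\beta_j:=
\begin{cases}
\dfrac1{Lj},&\sqrt r\le j\le r,\\[6pt]
0,&\text{otherwise}.
\end{cases}
\]
We have $\log(\sqrt r/2)\le L\le\sqrt r$.
Consequently,
\begin{equation}\label{eq:beta}
\sum_j\beta_j=1,\qquad\beta_j\le L^{-2},\qquad L\ge\tfrac14\log r.
\end{equation}

\begin{lemma}\label{lem:weights}
For all integers $s<l$,
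\[
\sum_{t\le s}\beta_{l-t}\sum_{k=s}^{l-1}\beta_{k-t}\le\frac3{L^2}.
\]
\end{lemma}

\begin{proof}
Put $d:=l-s$, $i:=s-t$ and $j:=k-t$.
The sum is at most
\[
\frac1{L^2}\sum_{j\ge1}\frac1j\sum_{i=\max\{0,j-d+1\}}^{j}\frac1{i+d}.
\]
The inner sum is at most $2j/d$ when $j\le d$, and at most $d/(j+1)$ when $j>d$.
Hence, the double sum is at most $2+d\sum_{j>d}\frac1{j(j+1)}\le3$.
\end{proof}

The following proposition is the core of the lower estimate.

\begin{prop}\label{prop:step}
Suppose that $\rho r$ divides $n$, and let $0<\varepsilon\le1$.
For every family $b=(b_I)_{I\in\cD_n}$ in $\cA$, there is a family $b'$ in $\cA$ such that
\begin{enumerate}[label=(\arabic*)]
\item $\norm{b'_I}\le\varepsilon\norm{b_I}$ for every $I\in\cD_n$;
\item $N_{\rho r}(b')\le4N_\rho(b)$;
\item $|\Theta(b)-\Theta(b')|\le\dfrac{112\,\lambda}{\varepsilon\log r}N_\rho(b)$.
\end{enumerate}
\end{prop}

\begin{proof}
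We may assume that $b\ne0$ and, by homogeneity, that $N_\rho(b)=1$.
Write $P_J:=P_J^\rho(b)$ for $J\in\cD^\rho$, and set
\[
\kappa:=\frac{\varepsilon^2L^2}{24}.
\]

{\bf Step $1$}. We define $b'$ on the layer $\cL_{\rho r}(R)$ of a fixed $R\in\cD^{\rho r}$.
For $0\le k<r$, let $\cG_k$ be the set of dyadic subintervals of $R$ of level $\ell(R)+k\rho$.
Thus, $\cL_{\rho r}(R)$ is the disjoint union of the layers $\cL_\rho(J)$ with $J\in\cG_l$ and $0\le l<r$.
For $-r\le t<0$, let $\cG_t:=\{R\}$.
Below, the indices $k,l$ always lie in $\{0,\dots,r-1\}$, while $t$ lies in $\{-r,\dots,r-1\}$.

For $Q\in\cG_t$, set
\[
P_{Q,k}:=\sum_{K\in\cG_k,\ K\subseteq Q}P_K,\qquad
h_{t,Q,l}:=\Big(\one+\kappa\sum_{k<l}\beta_{k-t}P_{Q,k}\Big)^{-1}.
\]
The indicator of a family of disjoint intervals has Carleson constant at most $1$, so $\norm{P_{Q,k}}\le1$.
By \eqref{eq:beta}, $\kappa\beta_{k-t}\le1$.
Applying Lemma~\ref{lem:resolvent} to $p_k=\kappa\beta_{k-t}P_{Q,k}$, we see that the positive element
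\[
Z_{t,Q}:=\sum_l\beta_{l-t}\,h_{t,Q,l}\,P_{Q,l}\,h_{t,Q,l}
\]
satisfies
\begin{equation}\label{eq:Z}
\norm{Z_{t,Q}}\le\frac2\kappa,\qquad Z_{t,Q}\le2\sum_l\beta_{l-t}P_{Q,l}.
\end{equation}

For $J\in\cG_l$ and $t<l$, let $J^t$ be the member of $\cG_t$ containing $J$, and write $h_{t,J}:=h_{t,J^t,l}$.
Note that $\sum_{-r\le t<l}\beta_{l-t}=1$.
For $I\in\cL_\rho(J)$, define
\[
g_I:=\sum_{t<l}\beta_{l-t}\,h_{t,J}\,b_I\,h_{t,J},\qquad b'_I:=b_I-g_I.
\]
Doing this for every $R\in\cD^{\rho r}$ defines $g$ and $b'$ on all of $\cD_n$.

{\bf Step $2$}. We prove (1).
Fix $J\in\cG_l$.
Since $\one-(\one+z)^{-1}\le z$ for $z\ge0$, we have
\[
\sum_{t<l}\beta_{l-t}(\one-h_{t,J})\le\kappa\sum_{t<k<l}\beta_{l-t}\beta_{k-t}P_{J^t,k}
=\kappa\sum_{k<l}\sum_{K\in\cG_k}c_KP_K,
\]
where
\[
c_K:=\sum_{t<k,\ K\subseteq J^t}\beta_{l-t}\beta_{k-t},\qquad K\in\cG_k,\quad k<l.
\]

We claim that $\Carl(c)\le6/L^2$.
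It suffices to test an interval $W\in\cG_s$ with $0\le s<l$.
If $k\ge s$ and $k>t$, then $W\cap J^t$ is a union of members of $\cG_k$.
Hence,
\[
\sum_{K\subseteq W}c_K|K|=\sum_{t<l}|W\cap J^t|\,\beta_{l-t}\sum_{k=s}^{l-1}\beta_{k-t}.
\]
By Lemma~\ref{lem:weights}, the terms with $t\le s$ add up to at most $3|W|/L^2$.
For $s<t<l$, we have $|J^t|\le2^{s-t}|W|$.
Moreover, Lemma~\ref{lem:weights} with $t$ in place of $s$ gives
\[
\beta_{l-t}\sum_{k=s}^{l-1}\beta_{k-t}=\beta_{l-t}\sum_{k=t}^{l-1}\beta_{k-t}\le\frac3{L^2}.
\]
Therefore, the terms with $t>s$ also add up to at most $3|W|/L^2$, and the claim follows.

Since $N_\rho(b)=1$ and $0\le h_{t,J}\le\one$, we obtain
\begin{equation}\label{eq:small}
\Big\|\sum_{t<l}\beta_{l-t}(\one-h_{t,J})^2\Big\|\le\Big\|\sum_{t<l}\beta_{l-t}(\one-h_{t,J})\Big\|\le\frac{6\kappa}{L^2}=\frac{\varepsilon^2}4.
\end{equation}
For $I\in\cL_\rho(J)$, write
\[
b'_I=\sum_{t<l}\beta_{l-t}(\one-h_{t,J})b_I+\sum_{t<l}\beta_{l-t}\,h_{t,J}\,b_I(\one-h_{t,J}).
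\]
By \eqref{eq:CS} and \eqref{eq:small}, each of the two sums has norm at most $\frac\varepsilon2\norm{b_I}$.

{\bf Step $3$}. We prove (2).
For every $R\in\cD^{\rho r}$,
\begin{align*}
P_R^{\rho r}(g)=\frac1r\sum_l\sum_{J\in\cG_l}P_J^\rho(g)
&\stackrel{\eqref{eq:q}}{\le}\frac1r\sum_l\sum_{J\in\cG_l}\sum_{t<l}\beta_{l-t}\,h_{t,J}P_Jh_{t,J}
=\frac1r\sum_t\sum_{Q\in\cG_t}Z_{t,Q}\\
&\stackrel{\eqref{eq:Z}}{\le}\frac2r\sum_l\sum_{t<l}\beta_{l-t}\sum_{J\in\cG_l}P_J=2P_R^{\rho r}(b).
\end{align*}
By \eqref{eq:q}, it follows that $P_R^{\rho r}(b')\le6P_R^{\rho r}(b)$.
Together with Lemma~\ref{lem:coarse}, this gives $N_{\rho r}(b')^2\le12$.

{\bf Step $4$}. We prove (3).
For every $R\in\cD^{\rho r}$,
\[
\sum_{I\in\cL_{\rho r}(R)}|I|f_I(g_I)=\sum_t\sum_{Q\in\cG_t}\Sigma_{t,Q},
\]
where
\[
\Sigma_{t,Q}:=\sum_{l>t}\ \sum_{J\in\cG_l,\ J\subseteq Q}\ \sum_{I\in\cL_\rho(J)}\beta_{l-t}|I|\,f_I\big(h_{t,Q,l}\,b_I\,h_{t,Q,l}\big).
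\]
Fix $t$ and $Q$.
We apply \eqref{eq:V} with $c_I=\beta_{l-t}$ and $y_I=h_{t,Q,l}b_Ih_{t,Q,l}$ for the intervals $I$ occurring in $\Sigma_{t,Q}$, and with $c_I=0$ for the others.
Here,
\[
\sum_Ic_I|I|\le\rho|Q|,\qquad\sum_Ic_Iq(y_I)\stackrel{\eqref{eq:q}}{\le}\rho Z_{t,Q}.
\]
Hence, by \eqref{eq:Z}, $|\Sigma_{t,Q}|\le2\lambda\rho|Q|\sqrt{2/\kappa}$.
There are $2r$ values of $t$, each $\cG_t$ is a partition of $R$, and $\sum_{R\in\cD^{\rho r}}|R|=n/(\rho r)$.
Therefore,
\[
|\Theta(b)-\Theta(b')|=|\Theta(g)|\le4\lambda\sqrt{\frac2\kappa}\le\frac{28\lambda}{\varepsilon L}
\stackrel{\eqref{eq:beta}}{\le}\frac{112\lambda}{\varepsilon\log r}.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:quant}}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
The upper estimate is Corollary~\ref{cor:upper}.

For the lower estimate, suppose first that $n=r^m$ with $r\ge16$ and $m\ge1$.
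Consider a factorization as above, and let $0<\varepsilon\le1$.
Starting from $b^{(0)}:=a$, apply Proposition~\ref{prop:step} successively with $\rho=1,r,\dots,r^{m-1}$.
We obtain families $b^{(1)},\dots,b^{(m)}$ such that
\[
\max_I\big\|b_I^{(s)}\big\|\le\varepsilon^s,\qquad N_{r^s}(b^{(s)})\le4^s,\qquad
\big|\Theta(b^{(s-1)})-\Theta(b^{(s)})\big|\le\frac{112\cdot4^{s-1}\lambda}{\varepsilon\log r}.
\]
By \eqref{eq:Theta},
\[
1=\Theta(a)\le\lambda\Big(\frac{38\cdot4^m}{\varepsilon\log r}+\varepsilon^m\Big).
\]
Taking the infimum over all factorizations gives
\begin{equation}\label{eq:lower}
\gamma(\BMO_{r^m})\ge\Big(\frac{38\cdot4^m}{\varepsilon\log r}+\varepsilon^m\Big)^{-1}.
\end{equation}

Now, let $n$ be large, and choose
\[
m:=\big\lceil\sqrt{\log\log n}\,\big\rceil,\qquad\varepsilon:=e^{-m},\qquad r:=\lfloor n^{1/m}\rfloor.
\]
Then, $r\ge16$, $r^m\le n$, $\log r\ge\frac{\log n}{2m}$ and $\varepsilon^m\le\frac1{\log n}$.
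By monotonicity and \eqref{eq:lower},
\[
\gamma(\BMO_n)\ge\frac{\log n}{76m(4e)^m+1}.
\]
Since $\log(4e)<3$, the denominator is at most $e^{3\sqrt{\log\log n}}$ for all sufficiently large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:quant}, $\gamma(\BMO_n)\to\infty$.
It follows from Proposition~\ref{prop:maurey} and \eqref{eq:local} that $\gamma((H^1)^*)=\infty$.
This proves (A).
For each space $X$ listed in (B), either $X$ or $X^{**}$ contains a complemented copy of $(H^1)^*$ (see Section~\ref{s2}).
Since $\gamma(X^{**})\le\gamma(X)$, we obtain $\gamma(X)=\infty$.
\end{proof}

\begin{remark}
We do not know whether the factor $e^{-3\sqrt{\log\log n}}$ in Theorem~\ref{thm:quant} can be replaced by a positive constant.
The theorem does show that the exponent $1/2$ in Proposition~\ref{prop:tree} is optimal.
Indeed, the tree of depth $d$ used in Corollary~\ref{cor:upper} satisfies
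$\gamma(X(\cT,w))\ge d^{-1/2}\gamma(\BMO_{2^d})\ge d^{1/2-o(1)}$.
\end{remark}

\section{Nest algebras and quotients by uniform algebras}\label{s5}

\subsection{A transference lemma}
Let $\cP_0$ be the space of analytic polynomials vanishing at $0$, and let $\mathrm m$ be the normalized Lebesgue measure on $\mathbb T$.

\begin{lemma}\label{lem:transfer}
Let $X$ be a Banach space.
Suppose that there are linear maps $U_k:\cP_0\to X$ and linear contractions $V_k:X\to H^1$, $k\ge1$, such that for all $h\in\cP_0$ and $j\ge0$,
\[
\limsup_{k\to\infty}\norm{U_kh}_X\le\norm{h}_1,\qquad\lim_{k\to\infty}\widehat{V_kU_kh}(j)=\widehat h(j).
\]
Then, $\gamma(X^*)=\infty$.
\end{lemma}

\begin{proof}
Fix $n$, and let $\alpha_n,\omega_n$ be given by Proposition~\ref{prop:maurey}.
The Fej\'er means $\sigma_N$ are contractions on $H^1$ which converge strongly to the identity and map $H^1_0$ into $\cP_0$.
Since $\BMO_n^*$ is finite-dimensional, we may choose $N$ with $\norm{\omega_n\sigma_N^2\alpha_n-\one}<\frac12$.
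Again by finite dimensionality, the hypotheses give
\[
\limsup_{k\to\infty}\norm{U_k\sigma_N\alpha_n}\le\norm{\alpha_n},\qquad
\lim_{k\to\infty}(\omega_n\sigma_NV_k)(U_k\sigma_N\alpha_n)=\omega_n\sigma_N^2\alpha_n.
\]
For large $k$, the product on the left has an inverse of norm at most $2$.
Thus, the identity of $\BMO_n^*$ factors through $X$ with constant at most $4\norm{\alpha_n}\norm{\omega_n}$.
The assertion follows from \eqref{eq:local} and Theorem~\ref{thm:quant}.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:nest}}
We use the classical correspondence between functions on the circle and Toeplitz matrices.

\begin{proof}[Proof of Corollary~\ref{cor:nest}]
If $\cN$ is finite, then the block triangular projection is bounded on $S_1(H)$ and on $B(H)$, so (1) and (2) hold.

Suppose that $\cN$ is infinite.
Let $X$ be either $S_1(H)\cap\Alg\cN$ or
\[
(\Alg\cN)_\perp:=\{y\in S_1(H):\Tr(xy)=0\text{ for all }x\in\Alg\cN\}.
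\]
The dual of the latter space is $B(H)/\Alg\cN$.
Hence, it suffices to prove that $\gamma(X^*)=\infty$ in both cases.

Fix $k\ge1$.
Choose $p_0<p_1<\dots<p_k$ in $\cN$ and unit vectors $e_i\in(p_i-p_{i-1})H$, $1\le i\le k$.
Let $e_{ij}:=\langle\,\cdot\,,e_j\rangle e_i$.
For $i<j$, we have $e_{ij}\in\Alg\cN$, and $\langle xe_i,e_j\rangle=0$ for all $x\in\Alg\cN$.
It follows that, for either choice of $X$,
\begin{equation}\label{eq:triangular}
e_{ij}\in X\quad\text{and}\quad\langle ye_i,e_j\rangle=0,\qquad i<j,\quad y\in X.
\end{equation}
For $h\in\cP_0$ and $y\in S_1(H)$, define
\[
U_kh:=\frac1k\sum_{i<j}\widehat h(j-i)e_{ij}=\frac1k\int_{\mathbb T}h(z)\sum_{i,j}z^{i-j}e_{ij}\,d\mathrm m(z),\qquad
(V_ky)(z):=\sum_{i,j}\langle ye_j,e_i\rangle z^{j-i}.
\]
The operator $\sum_{i,j}z^{i-j}e_{ij}$ has rank one and trace norm $k$, so $\norm{U_kh}_{S_1}\le\norm{h}_1$.
If $y=\langle\,\cdot\,,\eta\rangle\xi$, then $V_ky$ is a product of two functions whose $L_2$-norms are at most $\norm{\xi}$ and $\norm{\eta}$.
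Thus, $V_k:S_1(H)\to L_1(\mathbb T)$ is a contraction.
By \eqref{eq:triangular}, $U_k(\cP_0)\subseteq X$ and $V_k(X)\subseteq H^1$.
Finally,
\[
\widehat{V_kU_kh}(j)=\Big(1-\frac jk\Big)\widehat h(j),\qquad0\le j<k.
\]
By Lemma~\ref{lem:transfer}, $\gamma(X^*)=\infty$.
The same maps, acting on the $k$-th summand, apply to $X=\bigoplus_{N\ge1}^{\ell_1}T_1^N$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:uniform}}
The idea of transferring the theory of the circle to a proper uniform algebra by means of an almost unimodular function is due to Kislyakov \cite{K89} (see also \cite{GK01}).
We include a proof of the form of it that we need.

\begin{lemma}\label{lem:kislyakov}
If $A$ is a proper uniform algebra on $K$, then $\sup_{f\in B_A}\dist(\overline f,A)=1$.
\end{lemma}

\begin{proof}
Assume by contradiction that the supremum is less than some $c<1$.
For a closed subspace $Y\subseteq C(K)$, identify $Y^{**}$ with the weak$^*$ closure of $Y$ in the commutative von Neumann algebra $C(K)^{**}$.
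By Goldstine's theorem and weak$^*$ compactness, for every $F\in B_{A^{**}}$ there is $G\in A^{**}$ with $\|\overline F-G\|\le c$.

{\bf Step $1$}. Let $Y$ be a closed ideal of $A$, let $F\in B_{Y^{**}}$, and let $\chi$ be the spectral projection of $|F|$ corresponding to $\{1\}$.
We show that $\chi\in Y^{**}$.
Choose $G_j\in A^{**}$ with $\|\overline F^{\,j}-G_j\|\le c$, and let $G$ be a weak$^*$ cluster point of the bounded sequence $(F^jG_j)$.
Since $Y^{**}$ is a weak$^*$ closed ideal of $A^{**}$, we have $G\in Y^{**}$.
Since $|F|^{2j}\downarrow\chi$, we also have $G=\chi G$ and $\norm{\chi-G}\le c$.
Thus, $\chi$ is the norm limit of $\chi-(\chi-G)^j$.
These elements are polynomials in $G$ without constant term, so $\chi\in Y^{**}$.

{\bf Step $2$}. We find two close functionals which vanish on different ideals.
By the Stone--Weierstrass theorem, there are $f\in A$ and a measure $\mu\in A^\perp$ with $\int\overline f\,d\mu\ne0$.
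In particular, the image measure $f_*\mu$ is nonzero.
For almost every $z\in\mathbb C$, the function $(f-z)^{-1}$ is $|\mu|$-integrable.
The Cauchy transform of a nonzero compactly supported measure does not vanish almost everywhere \cite[Section~II.8]{G69}.
Hence, for uncountably many $z$, the formula
\[
\varphi_z(y):=\int_K\frac y{f-z}\,d\mu,\qquad y\in A,
\]
defines a nonzero bounded functional which vanishes on $(f-z)A$.
All these functionals lie in a continuous image of the separable space $L_1(f_*|\mu|)$.
After normalizing, we therefore find $z\ne z'$ and norm-one functionals $\varphi,\varphi'\in A^*$ such that
\[
\varphi|_{(f-z)A}=0,\qquad\varphi'|_{(f-z')A}=0,\qquad\norm{\varphi-\varphi'}<1.
\]

{\bf Step $3$}. Let $Y$ be the closure of $(f-z)A$, and let $\sigma\in C(K)^*$ be a norm-preserving extension of $\varphi'|_Y$.
Choose $F\in B_{Y^{**}}$ with $\sigma(F)=\norm{\sigma}$, and let $\chi\in Y^{**}$ be as in Step~1.
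Then, $|\sigma|(\one-|F|)=0$, so $\sigma$ is supported by $\chi$.
Since $\varphi'$ and $\sigma$ agree on $Y^{**}$, for every $y\in A$ we have
\[
\varphi'\big((f-z)(\one-\chi)y\big)=\sigma\big((f-z)(\one-\chi)y\big)=0.
\]
Also, $\varphi'((f-z')(\one-\chi)y)=0$.
Subtracting, we obtain $\varphi'((\one-\chi)y)=0$.
Since $\varphi$ vanishes on $Y^{**}$, it follows that $\varphi'(y)=(\varphi'-\varphi)(\chi y)$.
Hence, $1=\norm{\varphi'}\le\norm{\varphi'-\varphi}<1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
We apply Lemma~\ref{lem:transfer} to $X=A^\perp=(C(K)/A)^*$.
By Lemma~\ref{lem:kislyakov} and the Hahn--Banach theorem, there are $f_k\in A$ and $\mu_k\in A^\perp$ such that
\[
\norm{f_k}<1,\qquad\norm{\mu_k}=1,\qquad\int\overline{f_k}\,d\mu_k\to1.
\]
Write $\mu_k=\theta_k\nu_k$, where $\nu_k$ is a probability measure and $|\theta_k|=1$.
Then,
\begin{equation}\label{eq:close}
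\int|\theta_k-f_k|^2\,d\nu_k\le2-2\operatorname{Re}\int\overline{f_k}\,d\mu_k\to0.
\end{equation}
Hence, for fixed $i>j\ge0$,
\[
\int f_k^i\,\overline{f_k}^{\,j}\,d\nu_k=\int\theta_k^{i-j}\,d\nu_k+o(1)=\int f_k^{i-j-1}\,d\mu_k+o(1)=o(1),
\]
while $\int|f_k|^{2j}\,d\nu_k\to1$.
By the Stone--Weierstrass theorem,
\begin{equation}\label{eq:distribution}
\int\Phi(f_k)\,d\nu_k\to\int_{\mathbb T}\Phi\,d\mathrm m
\end{equation}
for every continuous function $\Phi$ on the closed unit disc.

For $h\in\cP_0$, write $h(z)=zh_0(z)$.
Let $P(w,z)$ be the Poisson kernel of the disc, and define
\[
U_kh:=h_0(f_k)\,\mu_k\in A^\perp,\qquad
(V_k\mu)(z):=\int_KP(f_k(t),z)\,d\mu(t),\quad\mu\in A^\perp,\ z\in\mathbb T.
\]
We have $\norm{V_k\mu}_1\le\norm{\mu}$.
Since $\mu$ annihilates the nonnegative powers of $f_k$,
\[
(V_k\mu)(z)=\sum_{j\ge1}\Big(\int\overline{f_k}^{\,j}\,d\mu\Big)z^j,
\]
so $V_k$ takes values in $H^1_0$.
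By \eqref{eq:distribution}, $\norm{U_kh}=\int|h_0(f_k)|\,d\nu_k\to\norm{h}_1$.
By \eqref{eq:close} and \eqref{eq:distribution}, for every $j\ge1$,
\[
\widehat{V_kU_kh}(j)=\int\overline{f_k}^{\,j}h_0(f_k)\,\theta_k\,d\nu_k\to\int_{\mathbb T}\overline z^{\,j}h_0(z)z\,d\mathrm m(z)=\widehat h(j).
\]
Lemma~\ref{lem:transfer} now gives $\gamma((C(K)/A)^{**})=\infty$.
Therefore, $\gamma(C(K)/A)=\infty$.
\end{proof}

\end{document}
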